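\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\av}{\textnormal{av}}
\newcommand{\pr}{\textnormal{pr}}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{The Memory Threshold of Parity Learning}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the memory needed to learn a vector in $\F_2^n$ from a stream of random linear equations. Gaussian elimination uses $n^2/4+O(n)$ bits. We show that the constant $1/4$ is optimal: for every $\eps>0$, a learner with $(1/4-\eps)n^2$ bits needs exponentially many equations, even to distinguish them from a uniformly random stream. This is the memory threshold conjectured by Steinhardt, Valiant and Wager. The statement was known with $1/6$ in place of $1/4$. Moreover, for affine branching programs we determine the memory requirement, up to $O(n\log n)$ bits, throughout the exponential range of sample sizes.
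\end{abstract}

\section*{Introduction}

This paper investigates the problem of \textit{parity learning} with bounded memory. A secret $s\in\F_2^n$ is chosen uniformly at random, and a learner reads a stream of samples $(a,\inner{a,s})$ with independent uniform $a\in\F_2^n$. Computation is free, but only a bounded number of bits can be carried from one sample to the next.

A learner that keeps its equations in reduced row echelon form stores about $k(n-k)$ bits when the rank is $k$. It therefore succeeds with $n^2/4+O(n)$ bits and $O(n)$ samples. Steinhardt/Valiant/Wager~\cite{SVW} conjectured that every learner needs either $n^2/4$ bits or $2^{n/4}$ samples. Raz~\cite[Thm.~1]{Raz} proved that exponentially many samples are needed with $\gamma n^2$ bits, for every $\gamma<1/20$. He also observed that the two conjectured constants cannot hold simultaneously, because $2^t$ samples allow a learner to work with about $(n-t)^2/4$ bits. What remains of the conjecture is the question whether $n^2/4$ is the point at which the sample complexity turns from exponential to linear.

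Raz's theorem has been extended to many other learning problems; see \cite{Raz17,GRT,BOY} among others. For parities, the best constant known to us is due to Farhat/Didehvar~\cite[Thm.~1]{FD}. Their bound applies to $2^{\kappa n}$ samples for every $\kappa<1$, and its coefficient tends to $1/6$ as $\kappa\to0$.

In this paper, we answer the question by proving Raz's theorem for every $\gamma<1/4$ (Theorem~\ref{T-Main} and Corollary~\ref{C-Learn}). No assumption is made on how the learner encodes its knowledge.

In the first part of the paper we consider learners whose knowledge is a subspace of equations. We show that a subspace which grows by random vectors, and may shrink arbitrarily, cannot be steered into a small family of subspaces without exceeding their dimension. The proof uses a polynomial that vanishes on the family, in the spirit of Dvir~\cite{Dvir} and of Balister/Bollob\'as/Lee/Narayanan~\cite[Sec.~6]{BBLN}.

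In the second part we turn to arbitrary learners. Following \cite{Raz}, we attach subspaces to memory states by grouping along popular equations. Raz's grouping captures the learner's entire knowledge, at the price of a constant fraction of $n^2$ bits. We can only afford a much coarser grouping, which leaves non-linear knowledge unaccounted for. We handle the latter by a descent. If the non-linear knowledge is small at a late time, we discard it and restart the learner there. Otherwise we plant additional secrets in the stream, and this shrinks the sets in which the secret is known to lie. Eventually we arrive at a learner that succeeds in a single step, which is impossible.

Two further ingredients have precedents. The removal of secrets that have become too likely goes back to \cite{Raz17,GRT}, and is combined with a uniform reference stream in \cite{FD}. Replacing uniform samples by samples from a hidden subspace is familiar from leakage-resilient cryptography~\cite{BKKV}.

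\paragraph*{Outline.} In Section~\ref{S-Main} we fix the model and state the main result. Section~\ref{S-Poly} contains the polynomial argument and the trade-off for affine programs. In Section~\ref{S-Mach} we introduce labeled machines. We prove Fourier estimates for regular machines in Section~\ref{S-Four}, and construct such machines in Section~\ref{S-Ext}. The effect of planting additional secrets is studied in Section~\ref{S-Lift}. In Section~\ref{S-Desc} we carry out the descent.

\section{Branching Programs and the Main Result}\label{S-Main}

In this section we state the main result and reduce it to the case of constant advantage. Logarithms are to base $2$.

\begin{defi}
A \textbf{program} of length $T$ and memory $m$ has layers $0,\ldots,T$ of at most $2^m$ states each, with a single state in layer $0$. A state outside the last layer and a sample in $\F_2^{n+1}$ determine a state of the next layer. Each final state carries an output. The \textbf{advantage} of a program with outputs in $\{0,1\}$ is the absolute difference between its probabilities of output $1$ on the samples $(a,\inner{a,s})$, for uniform $s$, and on independent uniform samples.
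\end{defi}

Randomized learners are covered as well, since their random choices can be fixed by averaging.

\begin{theo}\label{T-Main}
For every $0<\eps<1/4$ there exists $c>0$ such that, for all large $n$, every program with memory at most $(1/4-\eps)n^2$ and length at most $2^{cn}$ has advantage at most $2^{-cn}$.
\end{theo}

\begin{cor}\label{C-Learn}
For every $0<\eps<1/4$ there exists $c>0$ such that, for all large $n$, every program with memory at most $(1/4-\eps)n^2$ and length at most $2^{cn}$ outputs $s$ with probability at most $2^{-cn}$.
\end{cor}

\begin{proof}
Check the output against $n$ further samples, using one more bit of memory. A uniform stream passes with probability $2^{-n}$. Now apply Theorem~\ref{T-Main} with $\eps/2$ and decrease $c$.
\end{proof}

The theorem follows from a special case, whose proof is completed in Section~\ref{S-Desc}.

\begin{prop}\label{P-Half}
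For every $0<\eps<1/4$ there exists $\lambda>0$ such that, for all large $n$, every program with memory at most $(1/4-\eps)n^2$ and length at most $2^{\lambda n}$ has advantage less than $1/2$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{T-Main}]
Suppose that the advantage exceeds $2^{-cn}$. Run the program $\lceil 100\cdot2^{2cn}\rceil$ times. In each run replace the samples $(a,b)$ by $(a,b+\inner{a,s'})$ for a fresh uniform $s'$. This makes the runs independent. Counting the outputs takes $O(n)$ bits and gives advantage at least $1/2$, by Chebyshev's inequality. For $c=\lambda/4$ this contradicts Proposition~\ref{P-Half}, applied with $\eps/2$.
\end{proof}

We close this section with some notation. Let $E=\F_2^N$ and $\chi_w(x)=(-1)^{\inner{w,x}}$. Unless stated otherwise, $N=n+1$, so that the samples for the secret $s$ are uniform on the hyperplane orthogonal to $(s,1)$. For a non-negative function $\mu$ on $E$ we set $|\mu|=\sum_x\mu(x)$ and $\widehat\mu(w)=\sum_x\mu(x)\chi_w(x)$. For a function $\psi=\sum_wc_w\chi_w$ and a subspace $S\le E$ we set
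\[
 \|\psi\|_A=\sum_{w\in E}|c_w|,\qquad \av_S(\psi)=\Ex_{x\in S^\perp}\psi(x)=\sum_{w\in S}c_w .
\]
An inequality $f\le g$ between functions holds \textbf{up to total error} $e$ if $\sum\max(f-g,0)\le e$.

\section{Subspace Polynomials and Affine Programs}\label{S-Poly}

In this section we establish the estimate from which the constant $1/4$ originates. Let $1\le K\le N$, identify $E$ additively with $\F_{2^N}$, and let $\mathbb K$ be its algebraic closure. For $S\le E$ define
\[
 \cA_S=\Big\{c\in\mathbb K^K\ \Big|\ w^{2^K}+\sum_{i=0}^{K-1}c_iw^{2^i}=0\text{ for all }w\in S\Big\}.
\]
It suffices to impose these equations on a basis of $S$. If $w_1,\ldots,w_k$ are linearly independent over $\F_2$, then the Moore matrix $(w_l^{2^{i-1}})_{1\le i,l\le k}$ is invertible \cite[Lem.~3.51]{LN}. Hence $\cA_S$ is an affine space of dimension $K-\dim S$ if $\dim S\le K$. Otherwise it is empty, by counting roots.

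\begin{defi}
Let $F$ be a non-zero polynomial on $\mathbb K^K$. A subspace $S\le E$ is \textbf{$F$-safe} if $\dim S<K$ and $F$ does not vanish identically on $\cA_S$. In particular, $\{0\}$ is $F$-safe.
\end{defi}

\begin{lemma}\label{L-Poly}
Let $D$ be a positive integer.
\begin{enumerate}
\item For every family of at most $(D/K)^K$ subspaces $S$ of dimension $K$, there is a non-zero polynomial of degree at most $D$ that vanishes on all the sets $\cA_S$.
\item Let $S$ be $F$-safe, where $\deg F\le D$. Then there are at most $D2^K$ vectors $a\in E$ such that $F$ vanishes identically on $\cA_{S'}$ for some $S'\le S+\inner a$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) Each $\cA_S$ is a point, and there are $\binom{D+K}{K}>(D/K)^K$ monomials.

2) For such an $a$, the polynomial $F$ vanishes on $\cA_{S+\inner a}\subseteq\cA_{S'}$. Thus $a\notin S$, and $\cA_{S+\inner a}$ is a hyperplane of $\cA_S$. Different spaces $S+\inner a$ give different hyperplanes, because $\cA_{S+\inner{a,a'}}$ is strictly smaller. A non-zero polynomial of degree at most $D$ on $\cA_S$ vanishes on at most $D$ hyperplanes.
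\end{proof}

Following \cite{Raz}, a program is \textbf{affine} if each state carries a system of linear equations in $s$, the initial system is empty, and each system is implied by the previous one together with the sample just read.

\begin{theo}\label{T-Affine}
Let $0\le t\le n-2$ be an integer. An affine program of length at most $2^t$ whose final system determines $s$ with probability at least $1/2$ has memory at least $(n-t)^2/4-O(n\log n)$. Conversely, length $4n2^t$ and memory $(n-t)^2/4+O(n)$ suffice.
\end{theo}

\begin{proof}
Take $N=n$ and $K=\lfloor(n-t)/2\rfloor$, and consider the row spaces of the systems. There are at most $Z=2^{m+t+1}$ of them. Let $F\ne0$, of degree at most $D=\lceil KZ^{1/K}\rceil$, vanish on $\cA_S$ for those of dimension $K$. By Lemma~\ref{L-Poly}(2), dimension $K$ is reached with probability at most $2^tD2^{K-n}$. Hence $\log Z\ge K(n-t-K-2-\log K)$, which gives the lower bound.

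For the converse, which is essentially the observation of \cite{Raz} mentioned earlier, split the coordinates into blocks of size at most $n-t$. Solve for one block at a time, using only the samples that vanish on all later blocks. The expected number of samples is at most $2n2^t$. A state consists of $O(n)$ bits and a subspace of $\F_2^{n-t}$.
\end{proof}

\section{Labeled Machines}\label{S-Mach}

In this section we introduce a class of processes that is closed under the operations needed later. From now on $0<\eps<1/4$ is fixed, $N$ is large, and $m\le(1/4-\eps)N^2$. We set
\[
 u=\lfloor\eps N/200\rfloor,\qquad r=20u,\qquad K=\lfloor N/2\rfloor-5r,\qquad D=2^{N-K-2r},\qquad p=2\lceil250/\eps\rceil,
\]
and assume $T\le2^{u/100}$. Constants may depend on $\eps$. A quantity is \textbf{negligible} if it is $O(2^{-u/4})$.

\begin{defi}
A \textbf{machine} consists of a finite set of states $\om$, some of which are terminal, together with the following data.
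\begin{enumerate}
\item Each state has a \textbf{context} $Y(\om)\le E$ and a \textbf{label} $S(\om)\le V(\om):=Y(\om)^\perp$.
\item For non-terminal $\om$ and $a\in V(\om)$ there is a successor $\om a$, with $Y(\om a)=Y(\om)$ and $S(\om a)\le S(\om)+\inner a$. Every path has at most $T$ transitions.
\item Each state has a \textbf{target} $\cT_\om=L_\om\cup\{x\mid\phi_\om(x)\ge1\}$, given by a list $L_\om\subseteq E$ and a function $\phi_\om\ge0$. Both are invariant under translation by $Y(\om)$.
\item There is an initial measure $\nu$ on the states, of total mass at most $1$.
\end{enumerate}
\end{defi}

A machine can be run in two ways, both starting at a state $\om_0$ drawn from $\nu$. We do not normalize $\nu$. In the \textbf{uniform run} the samples are uniform on $V(\om_0)$. We denote by $\pi(\om)$ the probability that it visits $\om$, and set $\pi(\om,a)=\pi(\om)/|V(\om)|$.

In the \textbf{planted run} a secret $x$ is drawn uniformly from $S(\om_0)^\perp$, and the samples are uniform on $V(\om_0)\cap x^\perp$. Hence $x\in S(\om)^\perp$ at all times. This run ends at a terminal state or at the first \textbf{hit}, that is, when $x\in\cT_\om$. We denote by $\bar\mu_\om(x)$ the probability that it visits $\om$ with secret $x$, and by $\mu_\om$ the restriction of $\bar\mu_\om$ to $E\setminus\cT_\om$.

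\begin{rem}\label{R-Flow}
Suppose that functions $g$ and $e\ge0$ on the states satisfy
\[
 g(\om')\le\theta\,\nu(\om')+\sum_{\om a=\om'}\frac{g(\om)}{|V(\om)|}+e(\om')
\]
for some $\theta\ge0$. Then $g\le\theta\pi$ up to total error $(T+1)\sum e$. Indeed, by induction $g$ is bounded by the visiting measure of the uniform run started from $\theta\nu+e$.
\end{rem}

The \textbf{leakage} of a machine measures how predictable the equations dropped from its labels are. It is defined as
\[
 \sum_{\om'}\ \max_{w\notin S(\om')}\ \sum_{\substack{\om a=\om'\\ w\in S(\om)+\inner a}}\pi(\om,a),
\]
where an empty maximum is $0$.

\begin{defi}\label{D-Adm}
Let $j\le u/100$. A machine is \textbf{admissible of age $j$} if the following hold.
\begin{enumerate}
\item All contexts have dimension at most $j$, and $\sum_\om2^{-r\dim S(\om)}\le2^{m+3Nj}$.
\item For each $F\ne0$ of degree at most $D$, the initial label fails to be $F$-safe with probability at most $4^j2^{-r}$.
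\item The leakage is at most $2^{-18u}$.
\item We have $|L_\om|\le4^j2^{N/2}$ and $\|\phi_\om\|_A\le4^j2^{4u}$ for all $\om$, and $\sum_\om\pi(\om)\av_{S(\om)}(\phi_\om)\le4^j2^{-u}$.
\end{enumerate}
\end{defi}

The next lemma is the only place where the bound on the memory is used.

\begin{lemma}\label{L-Safe}
Assume (1) and (2) of Definition~\ref{D-Adm}, and let $F\ne0$ have degree at most $D$. In either run, the probability that some label is not $F$-safe is at most $4^{j+1}2^{-r}$.
\end{lemma}

\begin{proof}
At most $2^{m+2rN}$ labels have dimension $K$. Since $r\le\eps N/10$, we have
\[
 m+2rN\le N^2/4-2rN\le(N/2-5r-1)(N/2+2r)\le K\log(D/K).
\]
Lemma~\ref{L-Poly}(1) therefore provides a polynomial $F_0$ for these labels. Suppose that the current label is safe for both $F$ and $F_0$. The sample is uniform on at least $2^{N-j-1}$ vectors. By Lemma~\ref{L-Poly}(2), except with probability $2^{j+2-2r}$, neither polynomial vanishes on $\cA_{S'}$ for the next label $S'$. In that case $\dim S'\ne K$ by the choice of $F_0$, and so $S'$ is safe for both. A union bound concludes the proof.
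\end{proof}

\begin{prop}\label{P-OneStep}
The planted run of an admissible machine has a hit at time $0$ or $1$ with probability at most $2^{-u/2}$.
\end{prop}

\begin{proof}
At a loss of $4^j2^{-r}$ we may assume that the initial label has dimension less than $K$. At time $0$ the secret is uniform on $S(\om)^\perp$, and $\nu\le\pi$. A first transition $(\om,a)$ gives each point of $B^\perp$, where $B=S(\om)+\inner a$, mass at most $2\pi(\om,a)/|B^\perp|$. Thus the lists are hit with probability at most $3\cdot4^j2^{N/2+K-N}$. If $\om'=\om a$ and $\phi_{\om'}=\sum c_w\chi_w$, then
\[
 \av_B(\phi_{\om'})\le\av_{S(\om')}(\phi_{\om'})+\sum_{w\in B\setminus S(\om')}|c_w|.
\]
By (3) and (4), the sets $\{\phi\ge1\}$ are hit with probability at most $4^j(3\cdot2^{-u}+2\cdot2^{-14u})$.
\end{proof}

\section{Fourier Estimates for Regular Machines}\label{S-Four}

We now consider machines whose targets remove the secrets about which too much is known.

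\begin{defi}\label{D-Reg}
An admissible machine is \textbf{regular} if its leakage is at most $2^{-19u}$ and, for all $\om$,
\begin{enumerate}
\item $Y(\om)\subseteq\cT_\om$ and $\max\mu_\om\le2^{-N/2}|\bar\mu_\om|$,
\item fewer than $2^{5u}$ classes $w\in E/S(\om)$ satisfy $|\widehat{\mu_\om}(w)|>2^{-u}|\bar\mu_\om|$.
\end{enumerate}
\end{defi}

Throughout this section the machine is regular of age $j$. Let $0\le\rho\le\mu_\om$ and $V=V(\om)$. Then $\sum\rho^2\le2^{-N/2}|\bar\mu_\om|^2$, and Parseval's identity yields
\begin{equation}\label{e-Pars}
 \Ex_{a\in V}\,\widehat\rho(w+a)^2\le2^{j-N/2}|\bar\mu_\om|^2\quad\text{for all }w\in E.
\end{equation}
Similarly, if $U\le E$ has codimension at most $j$ and $\psi:U\to[0,1]$, then for all $z\in E$
\begin{equation}\label{e-Drift}
 \sum_x\mu_\om(x)\,\big|\Ex_{a\in U}\psi(a)\chi_a(x+z)\big|\le2^{j/2-N/4}|\bar\mu_\om|.
\end{equation}
Given a secret $x\notin Y(\om)$, the sample $a\in V$ has probability $(1+\chi_a(x))/|V|$. Hence $\rho$ sends the mass $(|\rho|+\widehat\rho(a))/|V|$ along the transition $(\om,a)$. Together with \eqref{e-Pars} and Remark~\ref{R-Flow} this shows that
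\begin{equation}\label{e-Dom}
 |\bar\mu_\om|\le\pi(\om)\quad\text{up to total error }2^{-N/5}.
\end{equation}

We need a stronger form of this inequality. For $\mu\ge0$ supported on $S^\perp$ define
\[
 \|\mu\|_S^p=\sum_{w\in E/S}\widehat\mu(w)^p=|S^\perp|\sum_{x_1+\cdots+x_p=0}\mu(x_1)\cdots\mu(x_p).
\]
The second expression shows that this norm is monotone in $\mu$. It equals $|\mu|$ if $\mu$ is constant on $S^\perp$.

\begin{prop}\label{P-Energy}
We have $\|\mu_\om\|_{S(\om)}\le\pi(\om)$ up to negligible total error.
\end{prop}

\begin{proof}
Consider first a transition $(\om,a)$. Write $\mu=\mu_\om$, $S=S(\om)$, $V=V(\om)$ and $B=S+\inner a$. The measure $\mu_{\om,a}$ sent along it is supported on $B^\perp$ and has transform $(\widehat\mu(w)+\widehat\mu(w+a))/|V|$. The inequality $(y+z)^p\le y^p+z^p+2^p(|y|^{p-1}|z|+|y||z|^{p-1})$ gives
\[
 |V|^p\|\mu_{\om,a}\|_B^p\le\|\mu\|_S^p+2^p\sum_{w\in E/S}|\widehat\mu(w)|^{p-1}|\widehat\mu(w+a)|.
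\]
Here we used that for $a\notin S$ a sum over $E/B$ is half the sum over $E/S$. For $a\in S$ the bound is immediate. By H\"older's inequality, $\sum|\widehat\mu|^{p-1}\le2^{N/p}\|\mu\|_S^{p-1}$. Thus \eqref{e-Pars} implies
\begin{equation}\label{e-Upd}
 |V|\,\|\mu_{\om,a}\|_B\le\|\mu\|_S+e_{\om,a},\qquad\text{where }e_{\om,a}\ge0\text{ and }\Ex_a\,e_{\om,a}\le2^{-N/5}|\bar\mu_\om|.
\end{equation}

Next, fix a state $\om'$ with label $S'$, and let $\Delta\subseteq E/S'$ be the set of classes in Definition~\ref{D-Reg}(2). The classes outside $\Delta$ contribute at most $2^{N/p-u}|\bar\mu_{\om'}|\le2^{-u/2}|\bar\mu_{\om'}|$ to $\|\mu_{\om'}\|_{S'}$. On $\Delta$ we apply the triangle inequality in $\ell_p(\Delta)$ to the pieces that make up $\mu_{\om'}$. These are the restrictions to $E\setminus\cT_{\om'}$ of the initial measure and of the incoming measures $\mu_{\om,a}$.

By monotonicity the initial piece contributes at most $\nu(\om')$. If $B/S'$ contains no non-zero element of $\Delta+\Delta$, then the classes of $\Delta$ are distinct modulo $B$, and the piece contributes at most $\|\mu_{\om,a}\|_B$. Any other piece contributes at most $2^{5u}|\mu_{\om,a}|$. By the leakage bound and \eqref{e-Dom}, these other pieces have mass at most $2(2^{10u-19u}+2^{-N/5})$, summed over all $\om'$. The result now follows from \eqref{e-Upd} and Remark~\ref{R-Flow}.
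\end{proof}

\section{Extensions of Machines}\label{S-Ext}

This section is devoted to the construction of regular machines. We start with the choice of labels, which is a variant of the grouping in \cite{Raz}.

\begin{lemma}\label{L-Label}
Every machine has a refinement with states $(\om,S')$ and labels $S'\ge S(\om)$, whose first coordinate evolves as before and which starts with $S'=S(\om_0)$, such that the following hold. The leakage is at most $2^{-19u}$, and the sum in Definition~\ref{D-Adm}(1) grows by a factor of at most $N+1$.
\end{lemma}

\begin{proof}
We treat the states $\om$ in topological order. Each transition from an already refined state into $\om$ has a mass in the uniform run, and a space $B\ge S(\om)$ spanned by its label and its sample. Apply the following procedure to $S=S(\om)$ and the set $I$ of all these transitions. As long as some $w\notin S$ lies in the spaces $B$ of remaining transitions that carry more than $2^{-r}$ times the original mass of $I$, remove those transitions and apply the procedure to them with $S+\inner w$. The transitions left at the end are sent to $(\om,S)$.

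Each call makes at most $2^r$ further calls. Thus there are at most $2^{rk}$ labels of dimension $\dim S(\om)+k$ over $\om$, which proves the second claim. Each transition takes part in at most $N+1$ calls, and so the leakage is at most $(N+1)(T+1)2^{-r}$.
\end{proof}

\begin{defi}
An \textbf{extension} of an admissible machine $\cM$ has states $(\om,y,z)$, with label $S(\om)$ and context $Y(\om)+\inner y$. The state $\om$ starts, evolves and terminates as in $\cM$. The vector $y$ stays fixed, and $z$ is a deterministically updated register with at most $2^N$ values. In a \textbf{plain} extension $y=0$. In a \textbf{planting} extension, which we only form for regular $\cM$, the vector $y$ is uniform on $S(\om_0)^\perp$ and the states with $y\in\cT_\om$ are also terminal.
\end{defi}

Thus the uniform run of a planting extension is the planted run of $\cM$. We say that the states of an extension, and of its refinement, \textbf{lie over} $\om$. The next result shows that the new equations in the refined labels cannot be predicted from $\om$.

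\begin{lemma}\label{L-Inherit}
Let $\cM$ be admissible of age $j\le u/100-1$, and let $\cM'$ be the refinement of an extension of $\cM$. For any functions $\psi_\om\ge0$ with $\|\psi_\om\|_A\le1$ we have, up to total error $2^{-16u}$,
\[
 \sum_{\om'\text{ over }\om}\pi'(\om')\,\av_{S(\om')}(\psi_\om)\le\pi(\om)\,\av_{S(\om)}(\psi_\om).
\]
\end{lemma}

\begin{proof}
Clearly $\cM'$ satisfies (1) and (2) of Definition~\ref{D-Adm} with age $j+1$. Let $\tilde\pi(\om)$ be the sum of $\pi'$ over $\om$. It equals $\pi(\om)$ in the plain case and $|\bar\mu_\om|$ in the planting case, where \eqref{e-Dom} applies. Let $q_\om(w)$ be the probability that the uniform run of $\cM'$ visits a state over $\om$ whose label contains $w$, with all labels so far of dimension less than $K$. Set $\Theta(\om)=\max_{w\notin S(\om)}q_\om(w)$. By Lemma~\ref{L-Safe} and the Fourier expression for $\av$, it suffices to show that $\sum\Theta\le2^{-17u}$.

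Fix a non-terminal $\om$ with $\tilde\pi(\om)>0$, and let $\Delta=\{w\notin S(\om)\mid q_\om(w)\ge2^{-r}\tilde\pi(\om)\}$. Then $|\Delta|\le2^{K+r}$. In the planting case, let $\rho_w\le\mu_\om$ be the distribution of $y$ on the non-terminal part of the event defining $q_\om(w)$. Call $a\in V=V(\om)$ \emph{exceptional} if $a\in\Delta+\Delta$ or, in the planting case, if $|\widehat{\rho_w}(a)|>2^{-r}\tilde\pi(\om)$ for some $w\in\Delta$. By \eqref{e-Pars} and $K\le N/2-5r$, the proportion of exceptional $a$ is at most
\[
 2^{2K+2r+j-N}+2^{K+3r+j-N/2}\le2^{-r}.
\]

We bound the contribution of $(\om,a)$ to $q_{\om a}(w)$ for $w\notin S(\om a)$. It never exceeds $2\tilde\pi(\om)/|V|$. We use this bound if $a$ is exceptional or if $w\in S(\om)+\inner a$; the latter case is controlled by the leakage of $\cM$. Otherwise $w$ and $w+a$ both lie outside $S(\om)$, at most one of them lies in $\Delta$, and the previous label must contain one of them. The contribution is then at most $(\Theta(\om)+4\cdot2^{-r}\tilde\pi(\om))/|V|$. Initial states contribute nothing. Remark~\ref{R-Flow} with $\theta=0$ gives
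\[
 \sum\Theta\le(T+1)\big(6(T+1)2^{-r}+2\cdot2^{-18u}+2\cdot2^{-N/5}\big)\le2^{-17u}.\qedhere
\]
\end{proof}

\begin{prop}\label{P-Reg}
The machine $\cM'$ of Lemma~\ref{L-Inherit} can be given targets such that it is regular of age $j+1$, and $\cT_{\om'}\supseteq\cT_\om+\{0,y\}$ whenever $\om'$ refines $(\om,y,z)$. We call it the \textbf{regularization} of the extension.
\end{prop}

\begin{proof}
We proceed in topological order, so that $\bar\mu=\bar\mu_{\om'}$ is known when $\om'$ is treated. It is invariant under $Y(\om')$. Set
\[
 L_{\om'}=(L_\om+\{0,y\})\cup Y(\om')\cup\{x\mid\bar\mu(x)>2^{-N/2}|\bar\mu|\},
\]
and start with $\phi_{\om'}(x)=\phi_\om(x)+\phi_\om(x+y)$. As long as the resulting $\mu=\mu_{\om'}$ violates Definition~\ref{D-Reg}(2), choose representatives $w$ of $2^{5u}$ offending classes. They lie in $V(\om')$ by invariance. Let $G$ be the average of the functions $\textnormal{sign}(\widehat\mu(w))\chi_w$, and add $4^{u+1}G^2$ to $\phi_{\om'}$.

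Since $|G|\le1$ and $\sum\mu G>2^{-u}|\bar\mu|$, each round removes mass at least $2^{-u-1}|\bar\mu|$ from $\mu$. Hence there are at most $2^{u+1}$ rounds. Moreover, $\|G^2\|_A\le1$ and $\av_{S(\om')}(G^2)=2^{-5u}$. The added terms thus have norm at most $2^{3u+3}$ and average at most $2^{3-2u}$ in total. The first two bounds in Definition~\ref{D-Adm}(4) follow. As $y\in S(\om')^\perp$, Lemma~\ref{L-Inherit} bounds the remaining sum by
\[
 2\cdot4^j(2^{-u}+2^{-12u})+(T+1)2^{3-2u}\le4^{j+1}2^{-u}.\qedhere
\]
\end{proof}

\section{Strategies and Their Lifts}\label{S-Lift}

In this section we show that planting several secrets has two effects. It restores a constant relative probability of success, and it shrinks sparse sets that contain the secret. All ages are assumed to remain at most $u/100$. This will be verified in Section~\ref{S-Desc}.

\begin{defi}
A \textbf{strategy} is a regular machine together with \textbf{regions} $C_\om\subseteq S(\om)^\perp$ and a \textbf{stake} $h(\om)\in[0,1]$ that satisfies $h(\om)=\Ex_{a\in V(\om)}h(\om a)$ at all non-terminal states. Its \textbf{mean stake} is $\bar h=\sum\nu h$. The planted run is \textbf{successful} if it ends with a hit and the secret lies in the regions of all visited states. Its payoff is then the stake of its last state, and otherwise it is $0$. The \textbf{value} of the strategy is the expected payoff.
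\end{defi}

Call a process $Z_i\in[0,1]$, defined up to a stopping time, an \textbf{almost martingale} if the expected sum of its absolute conditional drifts is $O(2^{-N/5})$. Optional stopping holds for such a process up to this error. We compute drifts with the Poisson summation formula: for $W\le U\le E$,
\begin{equation}\label{e-Poisson}
 \Ex_{a\in W}\psi(a)-\Ex_{a\in U}\psi(a)=\sum_{0\ne z\in W^\perp/U^\perp}\Ex_{a\in U}\psi(a)\chi_a(z).
\end{equation}

\begin{rem}\label{R-Stake}
By \eqref{e-Drift} and \eqref{e-Poisson}, the stake is an almost martingale in the planted run. This has two consequences.
\begin{enumerate}
\item Enlarging the targets lowers the value at most negligibly, since hits can only occur earlier. Thus a strategy passes to the regularization of a plain extension with negligible loss. We keep the stake and intersect each region with the annihilator of the new label.
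\item Let $f(\om,x)$ be the expected payoff of the run started at $\om$ with secret $x$. Then $f(\om,x)-h(\om)$ is at most the expected total drift of this run. Hence $\bar\mu_\om(x)f(\om,x)\le\bar\mu_\om(x)h(\om)$ up to negligible total error.
\end{enumerate}
\end{rem}

\begin{theo}\label{T-Lift}
Let $M\ge1$ be a constant, and consider a strategy of age $j$ with value $\eta\ge10^5\,2^{-M}\bar h$. There is a strategy of age $j+M$, its \textbf{lift}, whose paths lie over paths of the given one and which has the following properties. Here $\om'$ denotes a state over $\om$.
\begin{enumerate}
\item Up to negligible errors, its mean stake is $\eta$ and its value is at least $0.36\,\eta$.
\item We have $\pi'(\om')h'(\om')\le\pi'(\om')h(\om)$ up to negligible total error.
\item We have $|C_{\om'}|\le2^M|C_\om|$.
\item Let $\gamma>0$ be a constant. On the states with $0<|C_\om|\le\gamma|S(\om)^\perp|$ we have, up to negligible total error,
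\[
 \sum_{\om'\text{ non-terminal}}\pi'(\om')\,\frac{|C_{\om'}|}{|C_\om|}\le2\cdot4^M\gamma^{1/p}\,\pi(\om).
\]
\end{enumerate}
\end{theo}

\begin{proof}
\underline{The construction.} Let $\cM_0$ be the given machine. For $k<M$ let $\cM_{k+1}$ be the regularization of a planting extension of $\cM_k$, with planted vector $y_k$. In the first extension the register records whether $y_0$ has been in all regions so far. A state $\om'$ of $\cM_M$ determines $y_0,\ldots,y_{M-1}$ and states $\om^k$ of $\cM_k$, with $\om^0=\om$. We write $y_M$ for the secret of $\cM_M$. By Proposition~\ref{P-Reg} and the invariance of targets,
\begin{equation}\label{e-Nest}
 \cT_{\om^l}\supseteq\cT_{\om^k}+\inner{y_0,\ldots,y_{l-1}}\quad\text{for }k\le l.
\end{equation}
Let $C_{\om'}$ consist of the $x\in S(\om')^\perp$ such that $x+\sum_{k<M}v_ky_k\in C_\om$ for at least two vectors $v\in\F_2^M$. Then (3) holds. Put $Z(\om')=f(\om,y_0)$ if $y_0$ has been in all regions so far, and $Z(\om')=0$ otherwise. Let $h'$ be the stake that agrees with $Z$ on the terminal states.

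Applying \eqref{e-Dom} successively to $\cM_M,\ldots,\cM_{k+1}$ gives the following.
\begin{quote}
$(*)$ The planted run of $\cM_M$ visits a state over $\om^k$ with $y_k=x$ with probability at most $\bar\mu_{\om^k}(x)$, up to total error $O(2^{-N/5})$. For visits at which the run does not end, $\bar\mu$ can be replaced by $\mu$. The same holds for the uniform run if $k<M$.
\end{quote}

We claim that $Z$ and $h(\om)$ are almost martingales in both runs of $\cM_M$. Indeed, $Z$ would be a martingale if the samples were uniform on $U=V(\om)\cap y_0^\perp$. In \eqref{e-Poisson} each $z$ is represented by a vector $y_k+z'$ with $k\ge1$ and $z'\in\inner{y_0,\ldots,y_{k-1}}$. The function $\psi$ and the possible $z'$ are determined by $\om^k$. So $(*)$ and \eqref{e-Drift} for $\cM_k$ bound the drift. For $h$ take $U=V(\om)$ and $k\ge0$.

It follows that $\sum\pi'|h'-Z|$ is negligible and that the mean stake is $\eta$ up to a negligible error. Together with $(*)$ and Remark~\ref{R-Stake}(2), this also proves (2).

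\medskip
\underline{The value.} Draw $\om_0$ from $\nu$ and a uniformly random linear map $\xi:\F_2^{M+1}\to S(\om_0)^\perp$. Run $\cM_0$ to a terminal state on samples uniform in $V(\om_0)\cap(\textnormal{im}\,\xi)^\perp$. This experiment is invariant under $\textnormal{GL}_{M+1}(\F_2)$. Every ordered basis $b=(b_0,\ldots,b_M)$ yields a planted run of $\cM_M$, with $y_k=\xi(b_k)$. Let $\tau_b$ be the time at which it ends. We say that \emph{level $k$ is hit} if $y_k\in\cT_{\om^k}$ at time $\tau_b$. This relation does not hold for any $k$ at an earlier time.

The process $Z$ depends on $b$ only through $b_0$. As the number of bases is constant, $Z$ is an almost martingale up to the time $\tau'$, the maximum of $\tau_b$ over the bases with the given $b_0$. Likewise $h$ is an almost martingale up to the time $\tau''$, the maximum over all bases.

A non-zero $v\in\F_2^{M+1}$ \emph{survives} as long as $\xi(v)$ has been in all regions. Let $\zeta$ be the first time with at most $200$ survivors, and $\zeta=\infty$ if there is none. Fix $b$ and ignore negligible errors. We have $\Ex Z_{\tau_b}=\eta$, and $Z_{\tau_b}=0$ if no level is hit. We estimate the contribution of four events to this expectation.

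\underline{Case 1:} The highest level hit is $k$, where $1\le k<M$. By \eqref{e-Nest}, the class of $b_k$ is then the unique first non-zero class of $\F_2^{M+1}/\inner{b_0,\ldots,b_{k-1}}$ whose image enters the target of $\cM_k$. The states of $\cM_k$ do not depend on $b_k,\ldots,b_M$. Therefore, for every outcome of the experiment, this case occurs for a proportion at most
\[
 \sum_{k=1}^{M-1}\frac1{2^{M+1-k}-1}<\frac13+\frac17+\frac1{15}+\cdots<0.61
\]
of the bases with the given $b_0$. Replace $Z_{\tau_b}$ by $Z_{\tau'}$ and average over these bases. The contribution is at most $0.61\,\eta$.

\underline{Case 2:} We have $\tau_b<\zeta$, and at time $\tau_b$ at most one survivor lies outside $H=\inner{b_0,\ldots,b_{M-1}}$. The last set of survivors before time $\zeta$ does not depend on $b$. It contains $100$ vectors that are distinct and non-zero modulo $b_0$. A uniformly random linear form vanishing at $b_0$ takes pairwise independent values on them. By Chebyshev's inequality, less than $2\%$ of the hyperplanes through $b_0$ miss at most one of them. As in Case~1, the contribution is at most $0.02\,\eta$.

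\underline{Case 3:} Only level $0$ is hit. Then $Z_{\tau_b}\le h_{\tau_b}$, and $b_0$ is the unique first non-zero vector whose image enters the target of $\cM_0$. Replace $h_{\tau_b}$ by $h_{\tau''}$ and average over all bases. The contribution is at most $2^{-M}\bar h$.

\underline{Case 4:} We have $\zeta\le\tau_b$. By optional stopping, $(*)$ and Remark~\ref{R-Stake}(2), the contribution is at most the expectation of $h_\zeta$ on the event that $\zeta\le\tau_b$ and $b_0$ survives at time $\zeta$. As in Case~3, this is at most $200\cdot2^{-M}\bar h$.

The remaining outcomes contribute at least $0.37\,\eta-201\cdot2^{-M}\bar h\ge0.36\,\eta$. For those with $Z_{\tau_b}>0$, level $M$ is hit and two survivors lie in $b_M+H$. So the planted run of $\cM_M$ is successful. By \eqref{e-Dom} we may replace $Z$ by $h'$, and (1) follows.

\medskip
\underline{The regions.} Let $O(d)=|C_\om\cap(C_\om+d)|/|C_\om|$. This function has non-negative Fourier coefficients. Hence $\|O\|_A=O(0)=1$, and moreover $\av_{S(\om)}(O)\le\gamma$. By the definition of $C_{\om'}$,
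\[
 \frac{|C_{\om'}|}{|C_\om|}\le2^M\sum_{0\ne v\in\F_2^M}O\Big(\sum_kv_ky_k\Big).
\]
Fix $v$, and write the argument as $y_k+z$ with $z\in\inner{y_0,\ldots,y_{k-1}}$. Let $S=S(\om^k)$, so that $z\in S^\perp$. On $S^\perp$ the Fourier coefficients of $O(\,\cdot+z)$ have absolute sum at most $1$, and each is at most $\av_S(O)$ in absolute value. H\"older's inequality gives
\[
 \sum_x\mu_{\om^k}(x)O(x+z)\le\|\mu_{\om^k}\|_S\ \av_S(O)^{1/p}\le\|\mu_{\om^k}\|_S\ \gamma^{1/p}\big(1+\av_S(O)/\gamma\big).
\]
Sum over the states $\om^k$ over $\om$. By Proposition~\ref{P-Energy} and $k$ applications of Lemma~\ref{L-Inherit}, the result is at most $2\gamma^{1/p}\pi(\om)$ up to negligible total error. Now (4) follows from $(*)$.
\end{proof}

\section{Proof of the Main Result}\label{S-Desc}

We now carry out the descent. Let $0<\delta\le10^{-3}$ be a constant, to be chosen below, and set
\[
 J=\lceil p/\delta\rceil,\qquad\lambda=\delta/J.
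\]
We assume $T\le2^{\lambda N}$. Progress is measured by a length in which states with small regions count for little.

\begin{defi}
The \textbf{price} of a state of a strategy is $\pr(\om)=\lceil N|C_\om|^\lambda\rceil$. The \textbf{cost} of the strategy is the maximum of $\sum_{0<i<l}\pr(\om_i)$ over all paths $\om_0,\ldots,\om_l$ with $\nu(\om_0)>0$. A strategy of age $j$ is \textbf{strong} if $\bar h\ge2^{-j}$ and its value is at least $0.3\,\bar h$.
\end{defi}

Since $j\le u/100$, negligible errors are $o(\bar h)$ for a strong strategy. To \emph{add a timer} means to apply Remark~\ref{R-Stake}(1) to the plain extension whose register records, at time $i$, whether $i=0$ and the sum $\sum_{0<i'<i}\pr(\om_{i'})$. This raises the age by $1$ and does not increase any price.

\begin{prop}\label{P-Desc}
Given a strong strategy of age $j$ and cost at most $\Lambda$, where $\Lambda\ge N$, there is a strong strategy with
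\begin{enumerate}
\item age $j+J+23$ and cost at most $3\Lambda/4$, or
\item age $j+22$ and cost at most $(1-\delta/(32p))\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Add a timer. The value is still at least $\bar h/4$. Call a non-initial state \emph{late} if the recorded sum, together with the former price of the state itself, exceeds $\Lambda/2$. On any path, the interior states that are not late have total price at most $\Lambda/2$. The same holds for the interior states that come after a late state.

We \emph{release} some of the planted runs, treating the late states $\om$ in topological order. Let $\rho_\om(x)$ be the probability of arriving at $\om$ unreleased, with a secret $x$ that has been in all regions including $C_\om$. Let $t_\om$ be the $\lceil2^{-J}|S(\om)^\perp|\rceil$-th largest value of $\rho_\om$ on $S(\om)^\perp$. On arrival, using independent coins, release the part $\min(\rho_\om,t_\om)$. Denote its mass by $\nu'(\om)$. Then
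\begin{equation}\label{e-Flat}
 \min(\rho_\om,t_\om)\le2^J\nu'(\om)/|S(\om)^\perp|,
\end{equation}
while the unreleased part is supported on the set $R_\om=\{\rho_\om>t_\om\}\subseteq C_\om$, of size less than $2^{-J}|S(\om)^\perp|$.

\medskip
\underline{Case 1:} The released runs contribute at least $\bar h/8$ to the value. Replace the initial measure by $\nu'$. Let $g(\om)$ be the mass of the planted runs that reach $\om$ without having been released earlier, plus the mass of the runs released earlier when these are continued on uniform samples. The proof of \eqref{e-Dom} applies to $g$. Hence the new visiting probabilities are at most $\pi$, up to total error $2^{-N/5}$. This gives (3) and (4) of Definition~\ref{D-Adm}, and Lemma~\ref{L-Safe} gives (2). So the restarted machine is admissible of age $j+2$.

Regularize its trivial plain extension, and transfer the regions and the stake. The cost is at most $\Lambda/2$. By optional stopping in the old planted run, the mean stake is at most $(1+o(1))\bar h$, and the released runs lose only a negligible payoff when they are stopped at the enlarged targets. By \eqref{e-Flat} the new value is therefore at least $2^{-J}\bar h/9$. Theorem~\ref{T-Lift} applies with $M=J+20$. The lift is strong, and its cost is at most $(2^{\lambda M}+1/N)\Lambda/2\le3\Lambda/4$.

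\medskip
\underline{Case 2:} The unreleased runs contribute at least $\bar h/8$. Replace $C_\om$ by $R_\om$ at all late states. The value is still at least $\bar h/8$. Take the lift with $M=20$, whose mean stake $\bar h'$ is at least $\bar h/9$. Call a non-terminal state $\om'$ over a late state $\om$ \emph{bad} if $|C_{\om'}|>2^{-J/(2p)}|R_\om|$. For a path of the lift, let $W$ be the sum of $\pr(\om)$ over its bad states $\om'$.

Set $\theta=2^{-\delta/(2p)}\le1-\delta/(4p)$. Lifting multiplies prices by at most $\theta+1/N$ at interior states that lie over late states and are not bad, and by at most $1+20\lambda+1/N$ elsewhere. On a path with $W\le\Lambda/4$ the total interior price is thus at most
\[
 \theta\Lambda+(1-\theta)\Big(\frac\Lambda2+\frac\Lambda4\Big)+\Big(20\lambda+\frac1N\Big)\Lambda\le\Big(1-\frac{\delta}{32p}\Big)\Lambda=:\Lambda'.
\]
It remains to discard the other paths. Stakes are martingales in the uniform runs. In particular, the sum of $\pi(\om)h(\om)\pr(\om)$ over the non-terminal late states is at most $\Lambda\bar h$. Let $h'_{\rm end}$ be the final stake in the uniform run of the lift. Parts (2) and (4) of Theorem~\ref{T-Lift}, with $\gamma=2^{-J}$, give
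\[
 \Ex\,[h'_{\rm end}W]=\sum_{\om'\text{ bad}}\pi'(\om')h'(\om')\pr(\om)\le\big(2^{41-J/(2p)}+o(1)\big)\Lambda\bar h.
\]
As $J/(2p)\ge500$, the paths with $W>\Lambda/4$ contribute at most $\bar h'/100$ to $\Ex\,h'_{\rm end}$.

Add a timer, and empty the region of each non-initial, non-terminal state whose price brings the recorded sum above $\Lambda'$. The cost is now at most $\Lambda'$. Apply Remark~\ref{R-Stake}(2) and \eqref{e-Dom} at the first such state of a run. This shows that the value drops by at most $(1/100+o(1))\bar h'$. Hence the strategy is strong.
\end{proof}

Now we are ready to complete the proof.

\begin{proof}[Proof of Proposition~\ref{P-Half}]
Suppose that a program has advantage at least $1/2$. Regard it as a machine with zero contexts, zero labels and empty targets. Its refinement from Lemma~\ref{L-Label} is admissible of age $1$. Regularize the trivial plain extension of this refinement, and let $\eta$ be the probability of a hit.

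Half of the secrets have the form $(s,1)$. By the proof of \eqref{e-Dom}, with $\theta=1/2$ in Remark~\ref{R-Flow}, the part of $\bar\mu_\om$ on these secrets has mass at most $\pi(\om)/2$, up to total error $2^{-N/5}$. So the advantage is at most $2\eta+2\cdot2^{-N/5}$, and $\eta\ge1/5$. Take $C_\om=S(\om)^\perp$ and $h=1$. The lift with $M=20$ is a strong strategy of age $22$, and its cost is at most $T(N2^{\lambda N}+1)\le2^{3\lambda N}$.

Apply Proposition~\ref{P-Desc} until the bound on the cost is less than $N$. The first alternative occurs at most $8\lambda N$ times. The second occurs at most $96p\lambda N/\delta\le96\,\delta N$ times. The age therefore never exceeds
\[
 22+8\lambda N(J+23)+22\cdot96\,\delta N\le2200\,\delta N.
\]
We choose $\delta=10^{-8}\eps$. Then all ages, as well as $\log T$, are at most $u/100$, as required.

Every state with a non-empty region has price at least $N$. A successful run of the final strategy thus has no interior state, and its hit occurs at time $0$ or $1$. Since the strategy is strong, this has probability at least $0.3\cdot2^{-u/100}$. This contradicts Proposition~\ref{P-OneStep}.
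\end{proof}

We conclude with a comment on the exponent.

\begin{rem}
The proof gives $c=\Omega(\eps^3)$ in Theorem~\ref{T-Main}, whereas Theorem~\ref{T-Affine} shows that $c=O(\eps)$ is necessary. We have not determined the optimal dependence on $\eps$. In particular, we do not know whether the trade-off $(n-t)^2/4$ holds for arbitrary programs when $t$ is a fixed positive fraction of $n$.
\end{rem}

\begin{thebibliography}{10}

\bibitem{BBLN} P.~Balister, B.~Bollob\'as, J.~Lee, and B.~Narayanan. Line percolation. arXiv:1403.6851.

\bibitem{BOY} P.~Beame, S.~Oveis Gharan, and X.~Yang. Time-space tradeoffs for learning finite functions from random evaluations, with applications to polynomials. In \emph{Proc.\ COLT}, 2018.

\bibitem{BKKV} Z.~Brakerski, Y.~T. Kalai, J.~Katz, and V.~Vaikuntanathan. Overcoming the hole in the bucket: Public-key cryptography resilient to continual memory leakage. In \emph{Proc.\ FOCS}, 2010.

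\bibitem{Dvir} Z.~Dvir. On the size of Kakeya sets in finite fields. \emph{J.\ Amer.\ Math.\ Soc.}, 22:1093--1097, 2009.

\bibitem{FD} S.~Farhat and F.~Didehvar. Memory and sample complexity of learning parities and Boolean polynomials. arXiv:2612.42478.

\bibitem{GRT} S.~Garg, R.~Raz, and A.~Tal. Extractor-based time-space lower bounds for learning. In \emph{Proc.\ STOC}, 2018.

\bibitem{LN} R.~Lidl and H.~Niederreiter. \emph{Finite Fields}. Cambridge University Press, second edition, 1997.

\bibitem{Raz} R.~Raz. Fast learning requires good memory: A time-space lower bound for parity learning. In \emph{Proc.\ FOCS}, 2016. Numbering as in arXiv:1602.05161.

\bibitem{Raz17} R.~Raz. A time-space lower bound for a large class of learning problems. In \emph{Proc.\ FOCS}, 2017.

\bibitem{SVW} J.~Steinhardt, G.~Valiant, and S.~Wager. Memory, communication, and statistical queries. In \emph{Proc.\ COLT}, PMLR 49:1490--1516, 2016.

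\end{thebibliography}

\end{document}
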